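\documentclass{amsart}
\usepackage{amsmath, amssymb, hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

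\title{Finite slope automorphic forms of every weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Loeffler attached an eigenvariety to a reductive group compact modulo centre at infinity and a parabolic subgroup at $p$, and showed that its image in weight space is Zariski-open. I show that for definite unitary groups split at $p$, and for definite quaternion algebras, no weight is left out. Each irreducible component of the eigenvariety maps onto a component of weight space, and unless this map is finite, all its fibres are infinite. In every weight, the number of eigenforms of slope at most $h$ has exact order of magnitude $h^d$, where $d$ is the dimension of the unipotent radical. The same results hold for any other group whose eigenvariety carries a suitable family of Galois representations. The proof detects the slope of an eigenform through a $p$-adic differential equation.
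\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $G$ be a connected reductive group over a number field $F$, compact modulo centre at infinity. Let $\p \mid p$ be a prime of $F$, and $P$ a proper parabolic subgroup of $G$ over $F_\p$, with unipotent radical of dimension $d$. Loeffler \cite{L} constructs spaces $M_\kappa$ of overconvergent automorphic forms, indexed by the points of a weight space $\WW$, with a compact operator $U$ and an eigenvariety $D \to \WW$. These depend on a tame idempotent $e$, and on a representation $V$ of a compact open subgroup of the Levi factor, which we shall take to be locally algebraic. His main theorem \cite[thm.~3.12.3]{L} says that $D$ is equidimensional of the same dimension as $\WW$, with Zariski-open image. This leaves room for weights at which all the slopes escape to infinity. Our purpose is to rule these out.

Suppose that $G$ is a definite unitary group split above $\p$, or the multiplicative group of a totally definite quaternion algebra, or a restriction of scalars of one of these. We shall prove the following.
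\begin{enumerate}
\item[(A)] \emph{Every irreducible component of $D$ maps onto a connected component of $\WW$. Either this map is finite, or every one of its fibres is infinite} (theorem \ref{thm:onto}).
\item[(B)] \emph{Let $e$ be the idempotent of a tame level. For every $\kappa \in \WW(\Cp)$ with $M_\kappa \ne 0$, there is a constant $C$ such that the subspace of slope $\le h$ satisfies
\[ C^{-1} h^d \le \dim M_\kappa^{\le h} \le C h^d \]
for all large $h$} (theorem \ref{thm:count}).
\end{enumerate}
The prime $p$, its ramification, the parabolic, the level and the residual Galois representations are all unrestricted. As a by-product, $D \to \WW$ satisfies the valuative criterion of properness of Buzzard and Calegari \cite{BuCa}, over $\Cp$ (corollary \ref{cor:proper}).

We prove these statements for an arbitrary $G$ under the hypothesis that $D$ is \emph{of Galois type} (definition \ref{def:type}), and verify the hypothesis for the groups above in \S\ref{sect:examples}. I have not been able to remove it. So for the remaining groups allowed in \cite{L}, such as the exceptional groups, the results are conditional.

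The idea is as follows. The Galois representation of an eigenform determines a differential equation on a fixed annulus, with uniformly bounded coefficients. If the form has slope $s$, this equation has a solution whose Laurent expansion is concentrated in degrees comparable to $s$. In \S\ref{sect:local} we build a determinant which tests for such a solution. It gives an analytic function on part of the eigenvariety which is polynomially bounded in $h$, is a unit at given points of slope $\le h$, and is exponentially small at all points of a certain slope $h' = O(h)$. In \S\ref{sect:global} we use these functions to control how eigenvalues move as the weight varies.

\subsection{Relation to other work}

The openness of the image goes back to Coleman and Mazur \cite{CM}, who showed that a component of the eigencurve omits at most finitely many weights, and to Chenevier \cite{Ch} in higher rank. It is a formal property of Fredholm hypersurfaces, whereas surjectivity is not.

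Diao and Liu \cite{DL} proved that the eigencurve is proper, and Hattori and Newton \cite{HN} deduced that its components of finite degree are finite over weight space. Zhu \cite{Zhu} has recently proved properness for Hilbert eigenvarieties, under a hypothesis on Sen polynomials when there are several primes above $p$. The idea of controlling $U$ through Galois representations is taken from \cite{DL}. Properness, however, concerns a single family over a punctured disc, and does not formally prevent a component of infinite degree from omitting a weight.

When the group at $p$ is $\GL_2(\Q_p)$, the ghost theorem of Liu, Truong, Xiao and Zhao \cite{LTXZ} (see also \cite{Wang}) determines the slopes in every weight, under hypotheses on $p$ and the residual representation. Where it applies it is much more precise than (B). In higher rank, Ye \cite{Ye} obtains lower bounds for the number of eigenforms on definite unitary groups at locally algebraic weights and at certain limits of these. The upper bound in (B) is a standard estimate in the style of Wan \cite{Wan}; what is new is the lower bound at every weight.

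The differential equation we use is Berger's \cite{Berger}, and our analysis of it is suggested by the theory of $p$-adic exponents of Robba, Christol--Mebkhout and Dwork (see \cite{Ked}). Our treatment of flags is a variant of \cite[\S 6.3]{KPX}, using Drinfeld's compactification as in \cite{EGH}. The use of the Bernstein centre in \S\ref{sect:examples} is close to that in \cite{BD}.

\section{Slopes and differential equations}
\label{sect:local}

We normalise $\ord(p) = 1$, take real logarithms to base $p$, and fix a square root $\sqrt p$.

\subsection{Equations of rank one}

Let $I$ be a compact interval with distinct rational endpoints, and $R_I$ the ring of Laurent series $u = \sum u_k x^k$ over $\Cp$ converging for $\ord(x) \in I$. Put $|u|_r = \max |u_k| p^{-kr}$ and $|u|_I = \max_{r \in I} |u|_r$; for vectors and matrices we take the maximum over the entries. For irrational $r$, the completion $\KK_r$ of $R_I$ for $|\cdot|_r$ is a field. A nonzero vector $w$ over $\KK_r$ has $|w|_r \in p^{\Q - kr}$ for a unique integer $k = \deg_r w$. If $w$ has entries in $R_I$, then $\log |w|_r$ is convex in $r$, with derivative $-\deg_r w$.

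Let $\theta = x\,d/dx$, and let $c(u)$ be the constant term of $u$. Every $u \in \KK_r^\times$ is a constant times $x^{\deg_r u} u^+ u^-$, where $u^\pm - 1$ involves only positive powers of $x^{\pm 1}$ and $|u^\pm - 1|_r < 1$. In particular
\begin{equation}\label{eq:deg}
c(\theta u / u) = \deg_r u.
\end{equation}
Let $\theta_m$ multiply $x^k$ by the residue of $k$ in $[0, p^m)$. Then $\theta - \theta_m$ has norm $\le p^{-m}$. The operator $\theta_m$ is linear over the subring $R_I^{(m)}$ of series in $x^{p^m}$, over which $R_I$ is finite free.

\begin{lemma}\label{lem:rankone}
Given $\mu^0 \in R_I$, there are a subinterval $I'$ and $\epsilon > 0$ with the following property. If $|\mu - \mu^0|_I \le \epsilon$ and $0 < \delta \le \min(\epsilon, \dist(c(\mu), \Z_p))$, then $\theta + \mu$ is bijective on $R_{I'}$, and $|(\theta + \mu) u|_r \ge \delta |u|_r$ for all $r \in I'$.
\end{lemma}

\begin{proof}
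Suppose first that $\theta + \mu^0$ is bounded below by some $\delta_0 > 0$ on $\KK_r$, for some irrational $r \in I$. Choose $m$ with $p^{-m} < \delta_0$. Then $\theta_m + \mu^0$ satisfies the same bound. Its determinant over $R_I^{(m)}$ is therefore nonzero, and so is a unit on a small interval $I'$ around $r$. The norm of the inverse is continuous in the radius, so we may assume it is $< p^m$ on $I'$. By the Neumann series, $\theta + \mu^0$ has a bounded inverse, as do all nearby operators.

Otherwise, for each irrational $r \in I$ there are elements $u \in \KK_r^\times$ for which $\mu^0 + \theta u / u$ tends to $0$. Their factors $u^\pm$ then converge coefficientwise to $E^\pm = \exp(-\sum_{\pm k > 0} \mu^0_k x^k / k)$. So the coefficient of $x^k$ in $E^\pm$ is bounded by $p^{kr}$, for every such $r$. Hence $E^+$ and $E^-$ are units of $R_{I'}$, for any $I'$ in the interior of $I$. For $\epsilon$ small, $y = \sum_{k \ne 0} (\mu_k - \mu^0_k) x^k / k$ satisfies $|y|_{I'} \le p^{-2}$. The unit $E^+ E^- \exp(-y)$ then conjugates $\theta + \mu$ into the diagonal operator $\theta + c(\mu)$, for which the claim is clear.
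\end{proof}

The conclusion persists when $I'$ is shrunk.

\subsection{A determinant}

Fix integers $n, B \ge 1$ and $\mu_1^0, \dots, \mu_n^0 \in R_I$, and choose $I'$ and $\epsilon$ so that lemma \ref{lem:rankone} holds for all the $\mu_i^0$.

\begin{definition}\label{def:size}
A matrix $A \in M_n(R_I)$ has \emph{size} $s \ge 0$ and \emph{exponents} $(c_1, \dots, c_n)$ if $|A|_I \le B$, and $R_I^n$ has a basis $b_1, \dots, b_n$ such that, with $\partial = \theta + A$ and $\eps_i = b_1 \wedge \dots \wedge b_i$:
\begin{enumerate}
\item $\partial b_1 = 0$, and $\partial b_i \equiv \mu_i b_i$ modulo $b_1, \dots, b_{i-1}$, where $|\mu_i - \mu_i^0|_I \le \epsilon$ and $c(\mu_i) = c_i$;
\item $0 \le \deg_r \eps_i \le B(s+1)$ and $\deg_r b_1 \ge s/B - B$ for all irrational $r \in I$.
\end{enumerate}
We say $\lambda \in \Cp$ \emph{avoids} the exponents if $\dist(c_i - \lambda, \Z_p) \ge |p \lambda|$ for all $i$.
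\end{definition}

For finite $J \subset \Z$, let $W_J = \bigoplus_{k \in J} x^k \Cp^n$, and let $\pr_J$ be the projection onto it.

\begin{proposition}\label{prop:det}
There is a constant $C$, and for each integer $h \ge C$ an odd power $\lambda = \lambda(h)$ of $\sqrt p$ with $h^{-C} \le |\lambda| \le h^{-1}$, such that the following holds. Given $\gamma \in \Cp^n$, there are an integer $h' \in [h, Ch]$ and a finite set $J$ with this property. If $A$ has size $s \le h'$ and $\lambda$ avoids its exponents, then $Q = \lambda (\lambda - \partial)^{-1}$ exists on $R_{I'}^n$ and has norm $\le h^C$ for each $r \in I'$; and
\[ \Psi(A) = \det(1 - \pr_J Q \mid W_J) \]
satisfies:
\begin{enumerate}
\item $|\Psi(A)| \le h^C$;
\item $|\Psi(A)| = 1$ if $s \le h$ and $|c_i - \gamma_i| \le |\lambda|$ for all $i$;
\item $|\Psi(A)| < p^{-h/C}$ if $s = h'$.
\end{enumerate}
\end{proposition}

\begin{proof}
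\emph{The parameters.} Put $b = 100 B^2$ and $k_0 = 6B b^{n+1} h$. Let $q$ be the least power of $p$ exceeding $2Bk_0$, and $\lambda = q^n \sqrt p$. Call a pair $(i, k)$ \emph{resonant} for $(c_1, \dots, c_n)$ if $k$ is an integer in $[-k_0, k_0]$ and $|k + c_i| \le B/q$. Distinct integers in this range have $p$-adic distance at least $1/(2k_0) > B/q$, so there are at most $n$ resonant pairs. The intervals $[b^j h/(6B),\, 6B b^j h]$, for $1 \le j \le n+1$, are disjoint. Choose one of them, $J^+$, containing no $k$ that is resonant for $\gamma$, and set
\[ h' = b^j h, \qquad J = \Z \cap [h'/(3B),\, 3Bh']. \]

\emph{The resolvent.} For large $h$, lemma \ref{lem:rankone} applies to $\mu_i - \lambda$ with $\delta = |p\lambda|$. So $\lambda - \partial$ is bijective on each graded piece of the flag defined by the $b_i$, and hence on $R_{I'}^n$. Suppose an operator of norm $\le B$ is bounded below by $\delta_1$ on a stable subspace and by $\delta_2$ on the quotient. Then it is bounded below by $\delta_1 \delta_2 / B$. Applying this over the fields $\KK_r$, and using continuity in $r$, we find that $Q$ has norm $\le p^L$ for all $r \in I'$, where $0 \le L = O(\log h)$.

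\emph{The vectors not contracted by $Q$.} Fix an irrational $r$ and $\omega > 0$ with $r \pm \omega \in I'$. Let $W' \subseteq W_J$ be a subspace on which $|Qv|_r \ge |v|_r$. I claim that $\dim W' \le n$, and that $W' = 0$ in case (2).

By Gaussian elimination, $\KK_r^n$ has an orthogonal basis $(b_i')$ with $b_i' \equiv b_i$ modulo $b_1, \dots, b_{i-1}$. Let $0 \ne v \in W'$ and $w = Qv = \sum u_i b_i'$. Since $\partial w = \lambda(w - v)$, we have $|\partial w|_r \le |\lambda| |w|_r$. Choose $i$ maximising $q^i |u_i b_i'|_r$, so that
\[ |w|_r \le q^{n-1} |u_i b_i'|_r, \qquad |u_l b_l'|_r \le q^{-1} |u_i b_i'|_r \quad (l > i). \]
The $b_i'$-component of $\partial w$ now gives $|(\theta + \mu_i) u_i|_r \le (B/q) |u_i|_r$. By \eqref{eq:deg}, the integer $k = \deg_r u_i$ satisfies $|k + c_i| \le B/q$.

To locate $k$, consider $y = \eps_{i-1} \wedge w$, where $\eps_0 = 1$. We have $|y|_r = |u_i|_r |\eps_i|_r$, so $\deg_r y = k + \deg_r \eps_i$. Also
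\[ |y|_r \ge q^{1-n} |\eps_{i-1}|_r |v|_r, \qquad |y|_{r \pm \omega} \le p^L |\eps_{i-1}|_{r \pm \omega} |v|_{r \pm \omega}. \]
By convexity, $\deg_r y$ lies within $B(s+1) + (L + n \log q)/\omega$ of $J$. Hence $k$ lies within $2B(s+1) + O(\log h)$ of $J$. For large $h$ it follows that $(i,k)$ is resonant, and that $k \in J^+$ if $s \le h$. In case (2) the resonant pairs are those of $\gamma$, so this is impossible. In general, the coefficient of $x^k b_i'$ in $Qv$ is nonzero for some resonant pair $(i,k)$, so $W'$ embeds in a space of dimension $\le n$. This proves the claim.

\emph{The determinant.} Let $Q_J$ be the restriction of $\pr_J Q$ to $W_J$. There are orthogonal bases of source and target, for $|\cdot|_r$, in which $Q_J$ is diagonal. By the claim, at most $n$ of its singular values are $\ge 1$, and none are in case (2). So all exterior powers of $Q_J$ and of $1 - Q_J$ have norm $\le p^{nL}$, and in case (2) $Q_J$ has norm $< 1$. This gives (1) and (2).

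If $s = h'$, the degree of $b_1$ lies in $[h'/(2B), 2Bh']$ throughout $I$, at distance $\ge h$ from $\Z \setminus J$. Bounding the Laurent coefficients of $b_1$ at $r \pm \omega$, we see that $v = \pr_J b_1$ satisfies $|b_1 - v|_r \le p^{-\omega h} |v|_r$. As $Qb_1 = b_1$, we get $|(1 - Q_J) v|_r \le p^{L - \omega h} |v|_r$. Applying the adjugate of $1 - Q_J$ gives $|\Psi(A)| \le p^{(n+1)L - \omega h}$, which proves (3).
\end{proof}

\subsection{Flags}

Let $K/\Q_p$ be finite, with residue degree $f_K$ and absolute Galois group $G_K$. We write $\DD(\rho)$ for the $(\varphi, \Gamma)$-module over the Robba ring attached to a representation $\rho$ of $G_K$, or to a family of these \cite{Berger, BC, KPX}. For a character $\chi$ and a unit $\alpha$, let $\DD(\chi, \alpha)$ be the unramified twist of $\DD(\chi)$ in which $\varphi^{f_K}$ is multiplied by $\alpha$. We enlarge finite coefficient fields without comment.

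\begin{definition}
Let $\dim \rho = n$, and let $\Delta_1, \dots, \Delta_n$ be $(\varphi, \Gamma)$-modules of rank one. A \emph{flag of type $(\Delta_i)$} on $\rho$ is a collection of nonzero maps $\Delta_i \to \wedge^i \DD(\rho)$ satisfying the Pl\"ucker relations of a full flag. The images need not be saturated.
\end{definition}

\begin{lemma}\label{lem:closed}
Let $Y$ be a connected normal rigid space, with a continuous pseudocharacter $T : G_K \to \OO(Y)$ and families $\Delta_i$ of rank one. Consider the points $z$ at which some representation of trace $T_z$ has a flag of type $(\Delta_{i,z})$. If these are Zariski-dense in some nonempty open affinoid, then for every $z \in Y$ the semisimple representation of trace $T_z$ has such a flag.
\end{lemma}

\begin{proof}
Take first a family of representations over an affinoid. By \cite[thms.~4.4.3, 4.4.5]{KPX}, the cohomology of $\wedge^i \DD(\rho) \otimes \Delta_i^{-1}$ is computed, compatibly with base change, by a complex $C^0 \to C^1 \to C^2$ of finite projective modules. So the nonzero maps from $\Delta_i$, up to scalars, are parametrised by a closed subspace of the bundle of lines in $C^0$. The Pl\"ucker relations are closed conditions. By the proper mapping theorem, the fibres having a flag form a Zariski-closed set. Applying this to a degeneration over a disc shows that the existence of a flag passes to the semisimplification.

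Now let $Y_0 \subseteq Y$ be a connected open affinoid in which the given points are Zariski-dense. By \cite[lemma 7.8.11]{BCh}, a blow-up of an irreducible finite cover of $Y_0$ carries a family of trace $T$ which is semisimple on a dense Zariski-open set. By the above, the conclusion holds on all of $Y_0$. It spreads to $Y$ along chains of overlapping connected affinoids.
\end{proof}

\begin{lemma}\label{lem:tensor}
Suppose finitely many representations $\rho_v$ have flags of types $(\Delta_{v,i})_i$. Then $\bigotimes_{v,i} \wedge^i \rho_v$ has a flag whose type consists of fixed monomials in the $\Delta_{v,i}$, the first being $\bigotimes_{v,i} \Delta_{v,i}$.
\end{lemma}

\begin{proof}
Write the corresponding representation $\sigma$ of a product of general linear groups in a basis which makes the Borel subgroup triangular and begins with the highest weight vector. The wedge of the first $j$ columns of $\sigma(g)$ is a polynomial in $g$, invariant under right multiplication by upper unipotent matrices. It is therefore a multihomogeneous polynomial in the Pl\"ucker coordinates of $g$, into which we substitute the given flags.
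\end{proof}

\subsection{Families of Galois type}
\label{ssect:type}

Let $X$ be a reduced affinoid over a finite extension $E$ of $\Q_p$. Let $f : Y \to X$ be a map of rigid spaces and $a \in \OO(Y)^\times$, such that $|a| \le 1$ and $(f, a^{-1}) : Y \to X \times \A^1$ is finite. The \emph{slope} of a point $z$ is $s(z) = \ord a(z)$.

\begin{definition}\label{def:type}
We say $Y$ is \emph{of Galois type} if there are a finite extension $K/\Q_p$, a continuous pseudocharacter $T : G_K \to \OO(Y_{\rm red})$ of some dimension $n$, continuous characters $\chi_1, \dots, \chi_n : G_K \to \OO(X)^\times$, and a constant $C$, such that:
\begin{enumerate}
\item $T(g) \to n$ uniformly on $Y$ as $g \to 1$;
\item at each closed point $z$, the semisimple representation $\rho_z$ of trace $T_z$ has a flag of type $(\DD(\chi_{i,z}, \alpha_i))_i$, for some $\alpha_i$ with
\[ \ord \alpha_i \le C(s(z) + 1), \qquad s(z) \le C(\ord \alpha_1 + 1). \]
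\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:peak}
Let $Y$ be of Galois type and $\kappa \in X(\Cp)$. There are an affinoid neighbourhood $X'$ of $\kappa$, functions $c_1, \dots, c_n \in \OO(X')$, a constant $C$, and numbers $\lambda(h)$ as in proposition \ref{prop:det}, with the following property. For each integer $h \ge C$ and $\kappa' \in X'(\Cp)$, there are an integer $h' \in [h, Ch]$ and an analytic function $\Psi$ on the affinoid
\[ \Omega = \{ z \in f^{-1}(X') : s(z) \le h',\ \lambda(h) \text{ avoids } (c_i(f(z)))_i \} \]
such that $\ord \Psi \ge 0$ everywhere; $\ord \Psi \le C \log h$ at the points of slope $\le h$ above $\kappa'$; and $\ord \Psi > h/C$ at the points of slope $h'$.
\end{proposition}

\begin{proof}
We may assume that $Y$ is reduced and, after twisting, that $\chi_1 = 1$. We are free to enlarge $K$ and $E$.

\emph{Step 1: lattices.} By Procesi's form of the Nagata--Higman theorem \cite[\S 3]{Pr}, any product of $2^n$ matrices of order $n$ is a linear combination of shorter products. The coefficients are universal polynomials over $\Q$, without constant term, in the traces of nonempty products. Apply this to matrices $\rho_z(g) - 1$. If $T - n$ is small enough on $G_K$, which we arrange by enlarging $K$, it shows that the matrices $(\rho_z(g) - 1)/(12p)$ generate a bounded ring. So we can choose, for each $z$ separately, a basis in which $\rho_z \equiv 1 \bmod 12p$. We also arrange that $\chi_i \equiv 1 \bmod 12p$, and that $K(\mu_{p^\infty})/K$ is totally ramified. The $\rho_z$ are now equicontinuous, since the $j$th term of the lower $p$-central series of $G_K$ is open and acts trivially modulo $p^j$.

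\emph{Step 2: the differential equation.} We recall the construction of $\DD(\rho)$ for such $\rho$ in \cite[\S\S 3.2, 4.2]{BC}. Starting from the cocycle $U_g = \rho(g)$ over the period ring $\widetilde{\mathbf{A}}^{(0,1]}$, one repeatedly replaces $U_g$ by $Z^{-1} U_g\, g(Z)$. At first $Z$ is a finite sum $\sum_g g(y) U_g$, with $y$ a period of trace $1$. Later it is $1 + (1 - \gamma)^{-1}(1 - \tau) U_\gamma$, with $\gamma \in \Gamma$ and $\tau$ a normalised trace. The product of the $Z$'s converges to a matrix congruent to $1$, and after applying a fixed power of $\varphi$ its columns are a basis of $\DD(\rho)$.

Fix an embedding of the maximal unramified subfield of $K$ in $E$, so that elements of the Robba ring become Laurent series in a variable $x$. In the above basis, the matrices of $\varphi^{f_K}$ and of $\Gamma$ converge for $0 < \ord x \le r_0$, and are at distance $< 1$ from the identity for each $|\cdot|_r$. Here $r_0$ depends only on $K$.

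By equicontinuity, the same choices serve for all the $\rho_z$, and the convergence is uniform. Each step preserves the property of being a uniform limit of finite sums $\sum y_g \rho_z(g)$, with periods $y_g$ independent of $z$. Let $\cB_0$ be the uniform closure of the $E$-span of the functions $z \mapsto \rho_z(g)$. Applying continuous linear forms to the periods, we see that the Laurent coefficients of the matrices of $\Gamma$ lie in $\cB_0$. The same holds for the derived operator $\nabla$, since the series for the logarithm of $\gamma$ converges uniformly on a closed annulus when $\gamma$ is near $1$.

Choose $I \subset (0, r_0)$ on which $\nabla x$ has no zeros, and put $\partial = (x / \nabla x) \nabla$. Then $\partial = \theta + A_z$ on $\DD(\rho_z)$, where $(A_z)_z$ is a Laurent series over $\cB_0$ converging on $I$. In particular $|A_z|_I$ is bounded. Likewise $\partial$ multiplies the basis vector of $\DD(\chi_i)$ by a Laurent series over $\OO(X)$. We write this as $\mu_1 + \dots + \mu_i$, with $\mu_1 = 0$. Put $c_i = c(\mu_i)$ and $\mu_i^0 = \mu_i(\kappa)$, and define $X'$ by $|\mu_i - \mu_i^0|_I \le \epsilon$.

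\emph{Step 3: the size.} Let $\eps_i$ be the coordinate vector of the $i$th member of the flag at $z$, and $q = p^{f_K}$. Then $\Phi \cdot \varphi^{f_K}(\eps_i) = \alpha_i \eps_i$, for a matrix $\Phi$ with $|\Phi - 1|_r < 1$ on $(0, r_0]$. Applying the usual left inverse of $\varphi$ repeatedly to $\varphi^{f_K}(\eps_i) = \alpha_i \Phi^{-1} \eps_i$ shows that $\eps_i$ converges on $(0, r_0]$. Moreover
\[ \log |\eps_i|_{r/q} = \log |\eps_i|_r + \ord \alpha_i. \]
Hence $\deg_{r/q} \eps_i = q \deg_r \eps_i$, and convexity gives
\begin{equation}\label{eq:slope}
0 \le \frac{\ord \alpha_i}{(q-1) r} \le \deg_r \eps_i \le \frac{q \ord \alpha_i}{(q-1) r}.
\end{equation}
On $I$ we have the nonsingular equation $\partial \eps_i = (\mu_1 + \dots + \mu_i) \eps_i$, so $\eps_i$ vanishes nowhere. Since $R_I$ is a principal ideal domain, the Pl\"ucker relations give a basis with $\eps_i = b_1 \wedge \dots \wedge b_i$. Thus, for a suitable $B$ and all $z$ above $X'$, the matrix $A_z$ has size $s(z)$ and exponents $c_i(f(z))$.

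\emph{Step 4: analyticity.} Apply proposition \ref{prop:det} with $\gamma_i = c_i(\kappa')$. We must show that $z \mapsto \Psi(A_z)$ is analytic on $\Omega$, although the bases were chosen pointwise. Let $\cB$ be the uniform closure of $\OO(\Omega) \cB_0$, an algebra of matrix-valued functions on the closed points of $\Omega$. Its elements have traces in $\OO(\Omega)$, which is complete for the supremum norm.

For large $m$, the operators $\lambda - \theta_m - A_z$ are invertible on $R_{I'}^n$, and their inverses tend uniformly to $(\lambda - \partial)^{-1}$. They are given by a $p^m \times p^m$ block matrix, whose blocks are series in $x^{p^m}$ over $\cB$. By Newton's identities its characteristic polynomial is analytic in $z$ and $x^{p^m}$. Its determinant vanishes nowhere, so is a unit. By Cayley--Hamilton, the blocks of the inverse are again series over $\cB$. Letting $m \to \infty$, we find that $Q_J$ is a matrix over $\cB$, so $\Psi(A_z)$ is analytic.

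Multiplying by a power of $p$ of valuation $O(\log h)$ gives $\Psi$. The three estimates of proposition \ref{prop:det} hold at the closed points of affinoid subdomains defined over a finite extension of $E$, and hence at their $\Cp$-points.
\end{proof}

\section{The weight map}
\label{sect:global}

\subsection{Comparison of fibres}

Let $Y \to X$ be as in \S\ref{ssect:type}. We say $Y$ has \emph{polynomial growth} if its image in $X \times \A^1$ lies in the zero locus of a Fredholm series $\mathsf{F}(y)$ over $X$ with $\log \|\mathsf{F}\|_h = O(h^{d+1})$ for some $d$. Here $\|\cdot\|_h$ is the supremum norm on $X \times \{|y| \le p^h\}$.

We now work over $\Cp$. Let $\BB$ be the closed unit disc, with coordinate $t$. Fix a map $w : \BB \to X$, and a coherent sheaf $\cF$ on $Y_w = Y \times_X \BB$ which is flat over $\BB$. Let $\nu(t, h)$ be the dimension of the part of the fibre of $\cF$ at $t$ supported in slope $\le h$.

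\begin{lemma}\label{lem:newton}
Let $\cA$ be the complement in $\BB$ of finitely many open discs, and $t_1 \in \cA$. Let $h \le h'$ and $0 < \beta \le \alpha$ be rational. Let $\Psi$ be an analytic function on the part of $Y_w$ above $\cA$ of slope $\le h'$. Suppose that $\ord \Psi \ge 0$, that $\ord \Psi > \alpha$ in slope $h'$, and that $\ord \Psi \le \beta$ at the points of slope $\le h$ above $t_1$. Then there are an integer $N \ge \nu(t_1, h)$ and $g \in \OO(\cA)$ such that
\[ \ord g \ge 0, \qquad \ord g(t_1) \le N\beta, \qquad \nu(t, h') \ge N - \frac{\ord g(t)}{\alpha} \quad (t \in \cA). \]
\end{lemma}

\begin{proof}
The locus $\ord \Psi \le \alpha$ is finite over $\cA \times \{|y| \le p^\alpha\} \times \{|y'| \le p^{h'}\}$ via $(t, \Psi^{-1}, a^{-1})$, and $|y'| < p^{h'}$ on it. A map of affinoids is finite if its reduction is \cite[\S 6.3.5]{BGR}, so this locus is finite over the first two factors.

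The direct image of $\cF$ on this smooth surface is flat over $\cA$ with finite-dimensional fibres. It is therefore locally the cokernel of a square matrix, and its Fitting ideal is invertible. A product of connected affinoids in the line has trivial Picard group \cite[thm.~3.25]{vdP}, so the ideal has a generator $H = \sum H_j(t) y^j$. The zeros of $H(t, \cdot)$, with multiplicity, are the eigenvalues of $\Psi^{-1}$ on the fibre. None has $|y| < 1$, so we may normalise $H_0 = 1$.

For each $t$, the Newton polygon of $H(t, \cdot)$ has non-negative slopes, of which at most $\nu(t, h')$ are $\le \alpha$. Let $N$ be the number of slopes $\le \beta$ at $t_1$, and take $g = H_N$.
\end{proof}

For $0 \ne g \in \OO(\cA)$, let $\ord_\xi g$ be its Gauss valuation on the circle $\ord t = \xi$. We have $\ord g \ge \ord_\xi g$ on each residue disc of this circle contained in $\cA$, with equality on all but finitely many. We need the following form of Harnack's inequality.

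\begin{lemma}\label{lem:harnack}
Let $k, m \ge 1$ be integers, and
\[ \cA = \{ t \in \BB : |t^k - p^j| \ge |p|^{j+1} \text{ for } 0 \le j \le m \}. \]
Put $\xi_l = l/k$ for $1 \le l \le m$, and $\xi_l = (m + 2^{l-m-1})/k$ for $l > m$. If $g \in \OO(\cA)$ is nonzero and $\ord g \ge 0$, then $\ord_{\xi_{l+1}} g \le 3 \ord_{\xi_l} g$ for all $l \ge 1$.
\end{lemma}

\begin{proof}
Taking the norm under $t \mapsto t^k$, we may assume $k = 1$. The function $\phi(\xi) = \ord_\xi g$ is non-negative, and concave on each $[j-1, j]$ and on $[m, \infty)$. This settles the case $l > m$. For $l \le m$, it shows that the left derivative at $l$ is at most $\phi(l)$. Similarly, the Gauss valuation on $\ord(t - p^l) = \xi$ is concave and non-negative for $\xi \in [l, l+1]$, so its derivative at $l$ is at least $-\phi(l)$. The outward derivatives at a Gauss point sum to zero, and those in the remaining directions are $\ge 0$. So the right derivative of $\phi$ at $l$ is at most $2\phi(l)$.
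\end{proof}

\begin{theorem}\label{thm:compare}
Let $Y$ be of Galois type and of polynomial growth. Given $w$ and $\xi^* > 0$, there is a constant $C$ such that
\[ \nu(t, h) \le C\, \nu(0, Ch) \]
whenever $\ord t \ge \xi^*$ and $h \ge C$.
\end{theorem}

\begin{proof}
We may take $\xi^*$ rational and $h$ a large integer. Let $\nu_\xi(h)$ be the largest $N$ such that $\nu(t, h) \ge N$ on all but finitely many residue discs of the circle $\ord t = \xi$.

\emph{Step 1: reaching a small circle.} Fix a rational $\xi > 0$, and put $b = \max(1, \xi/\xi^*)$. Apply lemma \ref{lem:newton} at the given point $t$, with $\cA = \BB$, $\Psi = a$, $\beta = h$, $\alpha = 2bh$ and $h' = 3bh$. Since $\ord_{\xi^*} g \le Nh$, concavity gives $\ord_\xi g \le bNh$. Hence
\begin{equation}\label{eq:first}
\nu(t, h) \le 2 \nu_\xi(3bh).
\end{equation}
So it suffices to bound $\nu_\xi(h)$ for a single $\xi$ of our choice, and we may shrink the disc around $0$ and rescale $t$ by a power of $p$.

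\emph{Step 2: removing the resonances.} Apply proposition \ref{prop:peak} at $\kappa = w(0)$. After shrinking, $w(\BB) \subseteq X'$, and each $\tau_i(t) = c_i(w(t)) - c_i(\kappa)$ is either zero or a monomial times a function $\equiv 1 \bmod p$. If $c_i(\kappa) \notin \Z_p$, we may also assume $|\tau_i| < \dist(c_i(\kappa), \Z_p)$.

Suppose that $\lambda = \lambda(h_1)$ fails to avoid the exponents at $w(t)$, for some $h_1 \in [h, h^2]$. As $h$ is large, the offending $i$ has $c_i(\kappa) \in \Z_p$. So $\tau_i(t) \in \lambda + \Z_p + p\lambda \OO_{\Cp}$. Since $\lambda$ is an odd power of $\sqrt p$, it follows that
\[ |\tau_i(t)| \ge |\lambda|, \qquad \tau_i(t)^{2(p-1)} \in p^{\Z} (1 + \sqrt p\, \OO_{\Cp}). \]
The group $\Cp^\times / p^\Z (1 + p^2 \OO_{\Cp})$ is torsion, and the image of $1 + \sqrt p\, \OO_{\Cp}$ in it has finite exponent. So there is a $k$, independent of $h$, such that every such $t$ has $t^k \in p^j(1 + p^2 \OO_{\Cp})$ with $0 \le j \le m$, where $m = O(\log h)$. Thus $\lambda(h_1)$ avoids the exponents throughout the affinoid $\cA$ of lemma \ref{lem:harnack}.

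\emph{Step 3: moving towards the centre.} Let $\ell$ be the largest integer with $3^\ell \le \sqrt h$. Take $l \ge 1$ and an integer $h_1 \in [h, h^2]$. Choose $t_1$ on the circle $\xi_l$, in a residue disc contained in $\cA$, with $\nu(t_1, h_1) \ge \nu_{\xi_l}(h_1)$. Proposition \ref{prop:peak}, with $\kappa' = w(t_1)$, supplies a function for lemma \ref{lem:newton} with $\beta = O(\log h)$ and $\alpha = h/C$. By lemma \ref{lem:harnack}, $\ord_{\xi_{l+\ell}} g \le \sqrt h\, N\beta \le N\alpha/2$. Therefore
\[ \nu_{\xi_l}(h_1) \le 2 \nu_{\xi_{l+\ell}}(C h_1). \]
We have $\xi_l \ge h^{d+2}$ for some $l = O(\log h)$. So after a number of iterations bounded independently of $h$, we obtain $\nu_{\xi_1}(h) \le C' \nu_\xi(C'h)$ for some $\xi \ge h^{d+2}$.

\emph{Step 4: the centre.} Choose a rational $h'' \in [C'h, C'h + 1]$ such that $\mathsf{F}(\kappa, y)$ has no zero with $|y| = p^{h''}$. On that circle $|\mathsf{F}(\kappa, y)| \ge 1$, while for $\ord t \ge \xi$ we have
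\[ |\mathsf{F}(w(t), y) - \mathsf{F}(\kappa, y)| \le p^{-\xi} \|\mathsf{F}\|_{h''} < 1. \]
So there is no point of slope $h''$ above the disc $\ord t \ge \xi$. As in lemma \ref{lem:newton}, the part of slope $\le h''$ is then finite over this disc, and flatness gives $\nu_\xi(h'') = \nu(0, h'')$. Together with \eqref{eq:first}, this proves the theorem.
\end{proof}

\subsection{Irreducible components}

We now adopt the notation of \cite{L}. Thus $P = MN$ has opposite $\overline P = M \overline N$; $H$ is the maximal torus quotient of $M$; $G_0 = \overline N_0 M_0 N_0$ is the level at $\p$; and $\WW = \widehat H_0^{arith}$. The representation $V = V_{alg} \otimes V_{sm}$ is arithmetical and locally algebraic, and $D = D(e, V)$. Fix $\eta \in \Sigma^{++}$, let $U = [G_0 \eta G_0]$, and let $a$ be its eigenvalue. We say $D$ is of Galois type if its restriction to every affinoid $X \subset \WW$ is.

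These restrictions always have polynomial growth. Indeed, by \cite[thm.~3.7.2]{L}, $U$ factors through restriction from $(k-1)$-analytic to $k$-analytic functions on $N_0$, which multiplies the coefficients of degree $j$ by the $j$th power of a uniformiser. There are $O(j^d)$ basis monomials of degree $\le j$, so $\mathsf{F} = \det(1 - yU)$ satisfies
\begin{equation}\label{eq:growth}
\log \|\mathsf{F}\|_h = O(h^{d+1}), \qquad d = \dim N.
\end{equation}

\begin{theorem}\label{thm:onto}
Suppose $D$ is of Galois type. Let $Y$ be an irreducible component of $D$ over $\Cp$, lying above the connected component $\WW_0$ of $\WW$. Then $Y \to \WW_0$ is surjective. Either it is finite, or all its fibres are infinite.
\end{theorem}

\begin{proof}
Suppose the fibre at $\kappa$ is finite, possibly empty. Choose a rational $h_0$ which exceeds the slopes in this fibre and is not a slope of $U$ on $M_\kappa$. Above a small polydisc around $\kappa$ there is no point of slope $h_0$, so the part $Y'$ of $Y$ of slope $> h_0$ is open and closed there.

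Let $w$ parametrise a line through $\kappa$ in this polydisc. Since $Y'$ is equidimensional of dimension $\dim \WW$, the space $(Y'_w)_{\rm red}$ has no isolated points. Its fibres are discrete, so it is flat over $\BB$. Its fibre at $0$ is empty, and by theorem \ref{thm:compare} so are its fibres for $|t| < 1$. Hence, near $\kappa$, all points of $Y$ have slope $< h_0$.

The image of $Y$ in $\WW_0 \times \A^1$ is a component of the spectral variety, and so is the zero locus of a Fredholm series $\mathsf{F}_Y \ne 1$ \cite[\S 4]{Con}. By the above, $\mathsf{F}_Y$ specialises to polynomials of constant degree near $\kappa$. So it is a polynomial over $\WW_0$, whose leading coefficient does not vanish at $\kappa$. All fibres of $Y$ are therefore finite, and the same argument applies at every weight. Thus the leading coefficient is a unit, and $Y \to \WW_0$ is finite and surjective.
\end{proof}

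\begin{corollary}\label{cor:proper}
Suppose $D$ is of Galois type. If $\iota : \BB \setminus \{0\} \to D$ is a map over $\Cp$ such that $f \circ \iota$ extends to a map $w$ on $\BB$, then $\iota$ extends to $\BB$.
\end{corollary}

\begin{proof}
The bounded function $a \circ \iota$ extends to $\BB$. If it vanished at $0$, the graph of $\iota$ would be a closed curve in $D_w$, flat over $\BB$, with empty fibre at $0$. This contradicts theorem \ref{thm:compare}. So the slope is bounded, $\iota$ maps into an affinoid, and its coordinates extend across $0$.
\end{proof}

\subsection{The number of eigenforms}

Suppose now that $e$ is the idempotent of a tame level $K^\p$, and write $\nu(\kappa, h) = \dim M_\kappa^{\le h}$. Let $\sigma$ be the character of $H$ given by the determinant of the action of $M$ on $\operatorname{Lie} N$. The next result holds for every $G$.

\begin{proposition}\label{prop:classical}
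Let $\psi$ be a weight of finite order with $M_\psi \ne 0$. There is a constant $C$ such that $\nu(\psi \sigma^m, Cm) \ge m^d / C$ for all large $m$.
\end{proposition}

\begin{proof}
Fix a radius of analyticity. By \cite[thm.~3.9.2]{L}, the classical subspace $M^{cl}$ in weight $\psi \sigma^m$ is, as a $U$-module, a sum of twists of spaces $(U_{sm} \otimes \pi_\p)^{G_0}$, where $U_{sm}$ is independent of $m$. By uniform admissibility \cite{Be1} their dimensions are at most some fixed $j$. So the finite slope part of $M^{cl}$ is the image of $U^j$.

Its slopes are $O(m)$. Indeed, up to a scalar of valuation $O(m)$, a nonzero eigenvalue of $U$ is an eigenvalue of $\eta$ on the Jacquet module of some $\pi_\p$ (see the proof of \cite[lemma 3.9.3]{L}). The Bernstein centre of $M$ is finite over that of $G$ on each component \cite{Be2}. So the inverse of this eigenvalue satisfies a monic equation whose coefficients are eigenvalues of finitely many fixed Hecke operators at $\p$. These operators have norm $p^{O(m)}$, since the algebraic coefficient representation is a subquotient of a tensor product of $O(m)$ fixed ones.

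It remains to bound the rank of $U^j$. By \cite[\S 3.10]{L}, forms are $\overline P_0$-equivariant functions on $G(F) \backslash G(\A) / K^\p G_\infty^\circ$, and
\[ (U^j \phi)(g) = \sum_{u \in \overline N_0 / \eta^j \overline N_0 \eta^{-j}} \phi(g u \eta^j). \]
Let $Z$ be the kernel of the action of $G$ on $G / \overline P$. It is a normal subgroup contained in $M$, and centralises $N$ and $\overline N$. Call $g$ \emph{generic} if no element of $G(F) \setminus Z$ fixes $g_\p \overline P$. Such points are dense by Baire's theorem. Choose a generic $g_0$ at which some form of weight $\psi$ is nonzero, and let $g = g_0 \eta^{-j}$.

The points $g u \eta^j$ lie in distinct double cosets for $G(F)$ and $K^\p G_\infty^\circ \overline P_0$. For if those of $u$ and $u'$ agree, the element of $G(F)$ involved lies in $Z$. Then $\eta^{-j} u'^{-1} u \eta^j \in \overline P_0 Z \cap \overline N = \overline N_0$.

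By \cite[prop.~3.3.3]{L}, a form is a finite collection of functions $N_0 \to V$, each invariant under a group acting through a finite quotient. Our points correspond to distinct finite orbits. The stabiliser of the point $g_0$ lies in $Z$, so it acts only on the values of the functions. It has nonzero invariants there, by the choice of $g_0$ and because $\sigma$ is trivial on $Z$.

For some $c > 0$ and all large $m$, every polynomial function $N \to V$ of degree $\le cm$ is classical. This is because $\sigma$ defines an ample line bundle, with a section whose non-vanishing locus is the big cell. Such polynomials can have arbitrary jets of order $c'm$ at our finitely many points, for some $c' > 0$. Averaging, we obtain classical forms whose jets vanish at the points $g u \eta^j \ne g_0$, and whose jets at $g_0$ fill a space of dimension $\ge m^d / C$. For these forms, the jet of $U^j \phi$ at $g$ determines that of $\phi$ at $g_0$. So $U^j$ has rank at least $m^d / C$.
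\end{proof}

\begin{theorem}\label{thm:count}
Suppose $D$ is of Galois type, and let $\kappa \in \WW(\Cp)$ with $M_\kappa \ne 0$. Then there is a constant $C$ such that $C^{-1} h^d \le \nu(\kappa, h) \le C h^d$ for all large $h$.
\end{theorem}

\begin{proof}
Since $h\, \nu(\kappa, h) \le \log \|\mathsf{F}\|_{2h}$, the upper bound follows from \eqref{eq:growth}.

By the proof of \cite[prop.~3.6.2]{L}, the component of $\kappa$ contains a weight $\psi$ of finite order. It is a translate of the identity component, which is the image under an isogeny of the character variety of a free $\OO_{F,\p}$-module. That variety is an open polydisc over $\Cp$ \cite{ST}. So there is a map $w : \BB \to \WW$ with $w(0) = \kappa$ and $w(t_1) = \psi$, where $|t_1| < 1$. The spaces of forms are cut out by a norm-continuous family of idempotents, so $M_\psi \ne 0$.

The finite slope forms define a coherent sheaf on a nilpotent thickening of $D$, flat over $\WW$, and we apply theorem \ref{thm:compare} to its pullbacks. For a sufficiently divisible $m_0$, the formula $t \mapsto \psi \sigma^{m_0 t}$ defines a map $\BB \to \WW$. Taking $t \in p\Z$ and using proposition \ref{prop:classical}, we obtain the lower bound at $\psi$. A second application, to $w$, carries it to $\kappa$.
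\end{proof}

\section{Examples}
\label{sect:examples}

\subsection{Unitary groups and quaternion algebras}

Let $F^+/F$ be a finite extension of totally real fields, and $G = \Res_{F^+/F} G'$, where $G'$ is one of the following:
\begin{enumerate}
\item[(U)] the unitary group of a totally definite Hermitian space of dimension $m$ over a CM extension $\widetilde F / F^+$, in which the primes above $\p$ split;
\item[(Q)] the multiplicative group of a totally definite quaternion algebra over $F^+$, in which case we put $m = 2$ and $\widetilde F = F^+$.
\end{enumerate}
Below, $v$ runs over the primes of $F^+$ above $\p$ at which $P$ is proper. At these the group is $\GL_m(F_v^+)$, the Levi factor is a product of blocks, and we fix a place of $\widetilde F$ above $v$.

Each automorphic representation $\pi$ of algebraic weight has a semisimple Galois representation $\rho_\pi : G_{\widetilde F} \to \GL_m(\overline\Q_p)$, with these properties. At unramified places split over $F^+$ and prime to $p$, the trace of Frobenius is the eigenvalue of the standard Hecke operator. At $v$ it is de Rham, and its Hodge--Tate weights are, up to a sign convention and constant shifts, the entries of the highest weight. Its Weil--Deligne representation at $v$ agrees, up to semisimplification, with the Langlands parameter of $\pi_v |\det|^{(1-m)/2}$. See \cite{Lab, Shin, Car} for (U), and \cite{Sk} with the Jacquet--Langlands correspondence for (Q).

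\begin{theorem}\label{thm:examples}
For these groups, $D(e, V)$ is of Galois type, for every $P$, every $e$ and every locally algebraic $V$. Hence theorems \ref{thm:onto} and \ref{thm:count} and corollary \ref{cor:proper} hold for them unconditionally.
\end{theorem}

\subsection{Verification of the hypothesis}

\begin{proof}[Proof of theorem \ref{thm:examples}]
The property passes to closed subspaces and to smaller affinoids. So we may assume that $e$ is the idempotent of a tame level, and that $X$ is connected and contains a weight $\psi$ of finite order.

\emph{Step 1: classical points.} In case (U), the weights $\psi \omega$, with $\omega$ algebraic and in any given open cone, are Zariski-dense in $X$ and accumulate at each weight of the form $\psi\omega$. By the control theorem, as in \cite[\S 3.13 and corrigendum]{L}, each component of $D|_X$ therefore has an open affinoid in which classical points of weights $\psi\omega$, with $\omega$ as regular as we please, are Zariski-dense.

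In case (Q) the same holds if we also allow twists. Every weight near $1$ is the product of one trivial on the centre and one factoring through the reduced norm. The latter extends to a character of $G(F) \backslash G(\A)$ unramified outside $\p$. Multiplying a form by this character preserves the tame level, and twists all the data below in the same way. So we count such twists as classical.

\emph{Step 2: the pseudocharacter.} The unramified Hecke operators act on the Banach module of forms through matrices of a fixed order over $\Z[G_0]$ \cite[prop.~3.3.3]{L}. The action of $G_0$ on analytic vectors is continuous in operator norm. So these operators generate a ring whose closure $\mathbb{T}$, in the bounded functions on $D|_X$ with the supremum norm, is compact. Evaluation at the classical points is thus a closed embedding of $\mathbb{T}$ in a product of fields. By Chebotarev's theorem, as in \cite[\S 7.1]{Ch}, the traces of the $\rho_\pi$ come from a continuous pseudocharacter $G_{\widetilde F} \to \mathbb{T}$. Its restrictions $T_v$ to the decomposition groups are continuous for the supremum norm.

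\emph{Step 3: the Bernstein centre.} After a finite \'etale cover of $X$, extend the universal weight to a character $\Delta$ of $H(F_\p)$, trivial on a complement of the maximal compact subgroup. Consider the $\overline N_0$-invariant locally analytic functions on $G(F) \backslash G(\A)$, of the given tame level and with values in $V_{alg} \otimes \Delta$, which are smooth for $M_0$. They carry Emerton's Hecke action of the monoid of elements of $M(F_\p)$ contracting $\overline N_0$. Our forms are the $M_0$-invariants in the tensor product of this space with $V_{sm}$ \cite[\S 3.10]{L}.

Let $M_l \subseteq M_0$ be an open normal subgroup acting trivially on $V_{sm}$. An element $\z$ of the Bernstein centre of $M$ acts on $M_l$-invariants through a compactly supported function. So for large $b$, the element $\eta^b \z$ is a finite combination of strongly contracting double cosets. It defines a bounded operator on the Banach module of forms, commuting with the Hecke algebra. Adjoining finitely many such operators gives an eigenvariety $D'$, finite and surjective over $D|_X$, to which step 1 applies equally. Each of these $\z$ defines a function on $D'$ with
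\begin{equation}\label{eq:centre}
\ord \z \ge -C(s+1).
\end{equation}
At a classical point of weight $\psi\omega$, it is the eigenvalue of $\z$ on a constituent of $J_{\overline P}(\pi_\p) \otimes \Delta \omega^{-1}$.

Only finitely many Bernstein components have $M_l$-invariants. Choose $K$, containing every $F_v^+$, over which their Langlands parameters and $\psi$ become unramified. For each block, the characteristic polynomial of a Frobenius element of $K$ on the parameter has coefficients in the Bernstein centre, and invertible constant term. We adjoin these coefficients and the inverses of the constant terms. On the finite cover $D''$ of $D'$ which orders the roots in each block, we obtain units $\alpha_{v,1}, \dots, \alpha_{v,m}$. Their valuations are $O(s+1)$ in absolute value, by \eqref{eq:centre}. We list the blocks in the order in which the jumps of the Hodge filtration increase at dominant weights.

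Let $\chi_{v,i}$ be the character of $G_K$ given by the component of $\Delta^{-1}$ on the block of $i$, times a fixed crystalline character accounting for $V_{alg}$ and the constant shifts. After enlarging $K$, it is defined over $X$. At a classical point of weight $\psi\omega$, the representation $\rho_\pi|_{G_K}$ at $v$ is semistable, and $\chi_{v,i}$ is crystalline and has the $i$th Hodge--Tate weight of $\rho_\pi$ at each embedding. After rescaling the $\alpha_{v,i}$ by constants, the Frobenius eigenvalues of $\rho_\pi|_{G_K}$ are those of the modules $\DD(\chi_{v,i}, \alpha_{v,i})$.

\emph{Step 4: flags.} On an affinoid, the $\ord \alpha_{v,i}$ are bounded. So for $\omega$ sufficiently regular, Frobenius eigenvalues from later blocks have larger valuation. Ordering the eigenvalues by valuation thus gives a flag in $D_{\rm st}$, stable under Frobenius and monodromy, which corresponds to a point of $D''$. The determinant of its $i$th step is a line in $D_{\rm cris}$ of $\wedge^i \rho_\pi \otimes (\chi_{v,1} \cdots \chi_{v,i})^{-1}$. The Hodge filtration of this representation has all its jumps $\ge 0$, so by \cite{Berger} the line lies in its $(\varphi, \Gamma)$-module. We obtain a flag of type
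\[ \big( \DD(\chi_{v,1} \cdots \chi_{v,i},\ \alpha_{v,1} \cdots \alpha_{v,i}) \big)_i. \]
Above each component of $D'$, some component of the normalisation of $D''$ has an open affinoid in which these points are Zariski-dense. By lemma \ref{lem:closed}, the flags exist at all points of that component. So the semisimple representations $\rho_{v,z}$ of trace $T_{v,z}$ have such flags for every $z \in D|_X$.

The numbers $s_{v,i} = \ord(\alpha_{v,1} \cdots \alpha_{v,i})$ are $O(s+1)$, and they are non-negative by \eqref{eq:slope}. The product of the $\alpha_{v,i}$ over a block is, up to a constant, a value of the central character of that block. A power of $\eta$ is a product of the corresponding block scalars, their inverses, compact elements of the centre of $M$, and central elements of $G(F_\p)$. The last two kinds act by bounded operators with bounded inverses. So $s$ is a fixed linear combination of the $s_{v,i}$, up to a bounded error, and therefore $s \le C(1 + \sum s_{v,i})$.

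By step 2 and lemma \ref{lem:tensor}, the trace of $\bigotimes_{v,i} \wedge^i \rho_{v,z}|_{G_K}$ satisfies both conditions of definition \ref{def:type}.
\end{proof}

\end{document}
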